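\documentclass[11pt,reqno]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

\title{An $h$-principle for stable Hamiltonian structures\\
and their pseudo-Anosov representatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that stable Hamiltonian structures on a closed oriented 3-manifold satisfy a parametric, $C^0$-dense $h$-principle. In particular, two of them are exact stable homotopic if and only if their 2-forms are cohomologous and their Reeb fields are homotopic. So the stable Hamiltonian class of a transitive pseudo-Anosov flow remembers its homotopy class as a vector field and nothing else. We deduce that one exact class on a hyperbolic 3-manifold can contain arbitrarily many inequivalent pseudo-Anosov flows. This disproves a uniqueness theorem stated by Zung conditionally on the foundations of symplectic field theory. Our proofs use no holomorphic curves.
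\end{abstract}

\section{Introduction}

Let $M$ be a closed, connected, oriented 3-manifold. McDuff showed that nowhere vanishing closed 2-forms on $M$ are flexible:

\begin{thm}[{\cite{McD}; see also \cite[Section 2]{CV}}]\label{thm:mcduff}
For every $a\in H^2(M;\R)$, the inclusion of the space of nowhere vanishing closed 2-forms in the class $a$ into the space of all nowhere vanishing 2-forms is a weak homotopy equivalence.
\end{thm}

We prove that the same is true of stable Hamiltonian structures. Call a pair $(\omega,\lambda)$ a \emph{framed structure} if $\omega$ is a closed 2-form, $\lambda$ is a 1-form, and $\lambda\wedge\omega>0$. Its \emph{Reeb field} $R$ is defined by $\iota_R\omega=0$ and $\lambda(R)=1$. The pair is a \emph{stable Hamiltonian structure} (SHS) if $d\lambda=f\omega$ for some function $f$. A \emph{stable homotopy} is a smooth path of SHS, and it is \emph{exact} if $[\omega]$ is constant along it.

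\begin{mainthm}\label{thm:A}
Let $(\omega_k,\lambda_k)$ be a family of framed structures on $M$, parametrized by a compact manifold $K$ with possibly empty boundary. Suppose that over $\partial K$ the structures are stable and $[\omega_k]$ is locally constant. Then the family can be approximated in the $C^0$ norm, uniformly in $k$, by families of stable Hamiltonian structures $(\omega'_k,\lambda'_k)$ which agree with it over $\partial K$ and satisfy $[\omega'_k]=[\omega_k]$ for all $k$.
\end{mainthm}

Together with Theorem \ref{thm:mcduff}, this gives a complete classification.

\begin{mainthm}\label{thm:B}
For every $a\in H^2(M;\R)$, the map $(\omega,\lambda)\mapsto R$ is a weak homotopy equivalence from the space of SHS with $[\omega]=a$ to the space of nowhere vanishing vector fields. Two SHS are stable homotopic if and only if their Reeb fields are homotopic. They are exact stable homotopic if and only if, in addition, their 2-forms are cohomologous.
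\end{mainthm}

The closest earlier work is that of Cieliebak and Volkov \cite{CV}, who began the study of SHS up to homotopy. They proved the existence part of Theorem \ref{thm:B}, namely surjectivity on $\pi_0$. They also proved that on $S^3$ the map from homotopy classes of positive contact forms to stable homotopy classes is not bijective. The preprint version of their paper argues, conditionally on symplectic field theory (SFT), that this map is injective but not surjective, so that the 1-parametric $h$-principle fails. Theorem \ref{thm:B} shows that the map is surjective but not injective.

The proof of Theorem \ref{thm:A} has three steps.
\begin{enumerate}
\item We write $d\lambda$ as a finite sum of 2-forms carried by solid tori whose circle fibers are almost tangent to $R$. The summands are large, and they nearly cancel.
\item We split the solid tori into many thin ones and make these disjoint. This barely changes $\lambda$. A $C^0$-small change of $\omega$ then turns the fibers into closed orbits.
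\item Over $\partial K$, the last change must be made through stable structures. We prepare for it by making $f$ locally constant away from thin collars of invariant tori.
\end{enumerate}

Several ideas here come from elsewhere. Sullivan built closed forms from closed curves in a cone field \cite{Su}. Colin, Dehornoy, Hryniewicz, and Rechtman approximate $d\lambda$ by weighted closed orbits to find Birkhoff sections of contact Reeb flows \cite{CDHR}. Our disjoint tubes resemble the Mikado flows of Daneri and Sz\'ekelyhidi \cite{DS}. The device of replacing $f\omega$ by an exact form $\sigma(f)\omega$ is taken from \cite{CV}.

\subsection{Pseudo-Anosov flows}

Zung \cite{Zu} associates an SHS $(\omega_\varphi,\lambda_\varphi)$ to each transitive pseudo-Anosov flow $\varphi$ by blowing up finitely many orbits. It is a \emph{representative} of $\varphi$ in the sense of Section \ref{sec:flows}. His main theorem, stated contingent on the foundations of SFT, says that on a hyperbolic manifold the exact stable homotopy class of $(\omega_\varphi,\lambda_\varphi)$ determines $\varphi$ up to an orbit equivalence isotopic to the identity. On other manifolds it says that there are finitely many possibilities. He asks whether exactness can be dropped.

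We determine exactly when two flows lie in the same class, with or without exactness. The answer shows that the uniqueness statement is false.

\begin{mainthm}\label{thm:C}
Representatives of two transitive pseudo-Anosov flows on $M$ are stable homotopic if and only if the flows are homotopic as nowhere vanishing vector fields. The homotopy can be chosen exact whenever the 2-forms are cohomologous. Moreover:
\begin{enumerate}
\item[(a)] For each integer $n$ with $|n|\ge5$, the hyperbolic rational homology sphere obtained by $n$-surgery on the figure-eight knot carries an Anosov flow and a pseudo-Anosov flow with singular orbits whose representatives are exact stable homotopic.
\item[(b)] For every $N$, some closed hyperbolic 3-manifold carries $N$ pseudo-Anosov flows, no two of them orbit equivalent, with representatives in a single exact stable homotopy class.
\item[(c)] The unit tangent bundle of a closed oriented hyperbolic surface carries infinitely many contact forms with Anosov Reeb flows, no two orbit equivalent by a map isotopic to the identity, in a single exact stable homotopy class. The class also contains an SHS whose Reeb flow is the rotation of the fibers. All the homotopies can be chosen hypertight, meaning free of contractible closed orbits.
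\end{enumerate}
\end{mainthm}

Gabai and Li recently proved that a closed hyperbolic 3-manifold has only finitely many pseudo-Anosov flows up to orbit equivalence \cite{GL}; see also Bowden and Colin \cite{BC}. So $N$ cannot be replaced by $\infty$ in (b). Hyperbolic manifolds with arbitrarily many Anosov flows were found by Bowden and Mann \cite{BoM}. The new point in (b) is that the flows share a class.

Theorem \ref{thm:C} does not conflict with the rigidity and finiteness results of \cite{BM,CP,BTZ}, which compare genuine contact structures. Nor does it contradict the statements in \cite{Zu} on positive Birkhoff sections and Dehn surgery, although their derivation there passes through the main theorem.

\begin{rmk}
Part (c) identifies the step of \cite{Zu} that fails. The lemma of \cite[Section 4.2]{Zu} asserts that a primitive free homotopy class, all of whose orbits have the same Lefschetz index, is still represented after an exact stable homotopy. The homotopy from the geodesic flow to the rotation of the fibers is a counterexample. That argument composes the maps induced by many short cobordisms. We suspect that these maps need not be defined on compatible completions, but we do not analyze this.
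\end{rmk}

\subsection{Contact structures and foliations}

A positive or negative contact form $\alpha$ gives the SHS $(d\alpha,\alpha)$ or $(-d\alpha,\alpha)$, respectively. The following answers two further questions from \cite{Zu}.

\begin{cor}\label{cor:contact}
\begin{enumerate}
\item[(a)] Every SHS is stable homotopic to a positive contact form, by an exact homotopy if $[\omega]=0$. In particular, a pseudo-Anosov flow can lie in the class of a positive contact form without having a positive Birkhoff section.
\item[(b)] Positive and negative contact structures which are sufficiently $C^0$-close to the same cooriented foliation are exact stable homotopic.
\end{enumerate}
\end{cor}

\section{Preliminaries}

Fix a Riemannian metric on $M$ and write $\|\cdot\|$ for the $C^0$ norm. All forms are smooth, and families are continuous in the $C^\infty$ topology. Our constructions take families that are smooth in the parameter to families of the same kind, provided homotopies are made stationary near their ends before being concatenated.

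\subsection{Stable Hamiltonian structures}

We say that $\lambda$ \emph{stabilizes} $\omega$ if $(\omega,\lambda)$ is an SHS. We use four elementary facts.
\begin{enumerate}
\item[(F1)] The Reeb field of a framed structure preserves the volume form $\lambda\wedge\omega$, because $\iota_R(\lambda\wedge\omega)=\omega$ is closed.
\item[(F2)] If $d\lambda=f\omega$, then $df\wedge\omega=0$. Equivalently, $f$ is constant on Reeb orbits.
\item[(F3)] The forms stabilizing a given $\omega$ form a convex set.
\item[(F4)] An exact 2-form $\tau$ on $M$ has a primitive of norm at most $C\|\tau\|$ which depends linearly and continuously on $\tau$. Here $C$ depends only on the metric. One takes $d^*G\tau$, where $G$ is Green's operator; the kernel of $d^*G$ is $O(\dist^{-2})$, hence integrable.
\end{enumerate}

\subsection{Flows and their representatives}\label{sec:flows}

A continuous flow $\varphi$ on $M$ without fixed points has no arbitrarily short closed orbits. So for small $t>0$ the vector field $x\mapsto\exp_x^{-1}\varphi^t(x)$ is nowhere zero. We write $[\varphi]$ for its homotopy class. It is the class of the generating vector field when there is one. It is unchanged by time changes and by conjugation by homeomorphisms isotopic to the identity.

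\begin{lem}\label{lem:homotopic}
Let $\varphi,\psi$ be flows such that $\psi^t\varphi^s(x)\ne x$ for all $x\in M$ and all $s,t\ge0$ with $s+t$ positive and sufficiently small. Then $[\varphi]=[\psi]$.
\end{lem}
\begin{proof}
Use the vector fields $\exp_x^{-1}\psi^t\varphi^s(x)$ with $s+t$ fixed and small.
\end{proof}

Anosov flows count as pseudo-Anosov. Pseudo-Anosov flows on hyperbolic manifolds are transitive \cite{Mo}. Up to orbit equivalence, a transitive pseudo-Anosov flow is smooth away from its singular orbits \cite[Theorem 5.11]{AT}, and we take it so when discussing representatives.

We call an SHS a \emph{representative} of $\varphi$ if there are a link $B$ of nonsingular closed orbits of $\varphi$ and a fibration $\pi:M\setminus B\to S^1$ with two properties. First, the components of $B$ are also Reeb orbits, with the same orientations. Second, $\pi$ increases strictly along all other orbits of both flows. The structures $(\omega_\varphi,\lambda_\varphi)$ of \cite[Section 3]{Zu} are compatible with the signed open book of a Birkhoff section with nonsingular boundary, so they are representatives. We need nothing else about them. Representatives pull back to representatives under finite covers.

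\begin{lem}\label{lem:rep}
The Reeb field of a representative of $\varphi$ lies in the class $[\varphi]$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:homotopic}, it suffices to exclude short nonconstant loops made of a forward $\varphi$-segment and a forward Reeb segment. There are none in $B$, where the two flows have the same direction. Near $B$ both flows are smooth and tangent to $B$, so their angular speeds around $B$ are bounded. Hence a sufficiently short loop of this kind in $M\setminus B$ does not wind around $B$, and it is contractible in $M\setminus B$. But $\pi$ has positive degree on it.
\end{proof}

\section{Constructions}

\subsection{Tubes}

Let $D\subset\R^2$ be the closed unit disk and let $S^1=\R/\Z$. A \emph{tube} is an embedding $\Phi:D\times S^1\to M$, and its \emph{fibers} are the curves $t\mapsto\Phi(x,y,t)$. A \emph{tube form} is a 2-form equal to $b(x,y)\,dx\wedge dy$ in a tube and to zero outside it, where $b$ is supported in the interior of $D$. It is closed, and Poincar\'e dual to $\pm\int b$ times a fiber.

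Fix a framed structure and $0<\eps<\pi/2$. An \emph{$\eps$-curve} is a regular curve whose velocity makes an angle less than $\eps$ with $R$. An \emph{$\eps$-tube} is a tube whose fibers are $\eps$-curves. A closed piecewise smooth $\eps$-curve can be made smooth and embedded by an arbitrarily small change, since the allowed velocities form open convex cones. It is then the core of an $\eps$-tube.

\begin{lem}\label{lem:tubes}
Let $P\subset M$ be open and invariant under $R$. Every closed 2-form $\tau$ with compact support in $P$ is a finite sum of tube forms of $\eps$-tubes contained in $P$.
\end{lem}
\begin{proof}
Let $p\in P$, and fix a flow box around $p$ inside $P$. By (F1) and Poincar\'e recurrence, there are orbit segments which start arbitrarily close to $p$, leave the box, and end arbitrarily close to $p$. They lie in $P$. Bending the two ends of such a segment inside the box gives a closed $\eps$-curve $\ell_p\subset P$ through $p$, which we take smooth and embedded.

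We claim that closed $\eps$-curves span $H_1(P;\R)$. Each $p$ lies in a ball $B_p\subset P$ such that the two ends of $\ell_p$ can be moved from $p$ to any two points of $B_p$, keeping it an $\eps$-curve. Cut a loop $\ell\subset P$ into finitely many arcs, each contained in some $B_{p_i}$. Replace each arc by the perturbation of $\ell_{p_i}$ with the same endpoints. The result is a closed $\eps$-curve in the class $[\ell]+\sum_i[\ell_{p_i}]$. This proves the claim.

Since $H^2_c(P;\R)\cong H_1(P;\R)$, after subtracting tube forms we may assume that $\tau=d\mu$, where $\mu$ has compact support in $P$. By a partition of unity, we may assume that $\mu$ is supported in a coordinate ball $B$ whose closure lies in the interior of an $\eps$-tube $\Phi$ in $P$. Then $\mu$ is a sum of three terms $u\,dv$ with $u,v\in C_c^\infty(B)$. So it suffices to treat $\tau=du\wedge dv$.

Let $\beta$ be a tube form of $\Phi$ which equals $dx\wedge dy$ on $B$. For small $h>0$ and $i,j\in\{0,1\}$, the map
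\[
\Psi_{ij}(x,y,t)=(x+ihu,\;y+jhv,\;t)
\]
is a diffeomorphism supported in $B$ and $C^1$-close to the identity. So $\Psi_{ij}^{-1}\circ\Phi$ is an $\eps$-tube, and $\Psi_{ij}^*\beta$ is a tube form for it. Finally,
\[
\Psi_{11}^*\beta-\Psi_{10}^*\beta-\Psi_{01}^*\beta+\Psi_{00}^*\beta=h^2\,du\wedge dv.\qedhere
\]
\end{proof}

\subsection{Separating the fibers}

Fix finitely many tubes $\Phi_j$, which may overlap, with tube forms $\beta_j=b_j\,dx\wedge dy$. Let $\delta=1/N$ for a large integer $N$. For $m\in\Z^2$, put $Q_m=\delta m+(-\delta,\delta)^2$. We consider only the pairs $(j,m)$ for which $Q_m$ meets $\supp b_j$. For large $N$ these squares lie in $D$. In this subsection and the next, constants in $O(\cdot)$ are independent of $\delta$ and $m$.

\begin{lem}\label{lem:separate}
For every $\eta>0$ there is $d>0$ such that the following holds for all large $N$. There are smooth maps $g_{jm}:S^1\to\R^2$ with $|g_{jm}|\le\delta/2$ and $|g_{jm}'|\le\eta$ such that the curves
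\[
\gamma_{jm}(t)=\Phi_j\bigl(\delta m+g_{jm}(t),\,t\bigr)
\]
are at distance at least $d\delta$ from one another.
\end{lem}
\begin{proof}
We use the Lov\'asz local lemma \cite[Chapter 5]{AS}. It says that finitely many events can all be avoided if each has probability at most $p$, each is independent of the collection of all but at most $q$ of the others, and $ep(q+1)\le1$.

Fix a smooth $\chi:\R\to[0,1]$ which equals $1$ on $[0,1]$ and is supported in $(-1,2)$. Put
\[
g_{jm}(t)=\delta\sum_{i\in\Z/N}\chi(Nt-i)\,v_{jmi},
\]
where the $v_{jmi}$ are independent and uniformly distributed in a disk about the origin. Choose its radius, independently of $N$, so small that the required bounds on $g_{jm}$ always hold.

Let $s_{jmi}$ be the segment $\gamma_{jm}([i\delta,(i+1)\delta])$. For $d\le1$, let $E_{jmi}$ be the event that this segment comes within $d\delta$ of a curve other than $\gamma_{jm}$. The implied constants below are also independent of $d$.

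The maps $\Phi_j$ are bi-Lipschitz. Each segment has length $O(\delta)$ and stays within $O(\delta)$ of its unperturbed position. So only $O(1)$ segments can ever come within $\delta$ of a given one. It follows that each event depends on $O(1)$ variables, and each variable affects $O(1)$ events. Thus we can take $q=O(1)$.

Now condition on all variables except $v=v_{jmi}$. This fixes the other curves. Their relevant segments are covered by $O(1/d)$ balls of radius $d\delta$. If $E_{jmi}$ occurs, then $s_{jmi}$ meets one of the concentric balls of radius $2d\delta$. In the coordinates of $\Phi_j$, the segment is the graph of a fixed Lipschitz function of $t$, with Lipschitz constant at most $\eta$, translated by $\delta v$. So the values of $v$ for which it meets a given ball form a set of diameter $O(d)$, and hence of area $O(d^2)$. Therefore $E_{jmi}$ has probability $O(d)$. The local lemma applies once $d$ is small, independently of $N$.
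\end{proof}

The next lemma bounds the cost of moving flux within one square.

\begin{lem}\label{lem:primitive}
Let $\zeta$ be a closed 2-form with compact support in $(-\delta,\delta)^2\times S^1$, whose integral over $(-\delta,\delta)^2\times\{0\}$ is zero. Then $\zeta$ has a compactly supported primitive of norm at most $C\delta\|\zeta\|$, where norms are Euclidean and $C$ is universal.
\end{lem}
\begin{proof}
Let $\alpha=\int_{-\delta}^x\iota_{\partial_x}\zeta\,dx$, so that $d\alpha=\zeta$. For $x$ near $\delta$, the form $\alpha$ equals a closed, compactly supported 1-form $\bar\alpha$ in the variables $(y,t)$. By hypothesis its integral across the annulus is zero. So $\bar\alpha=dF$, where $F$ has compact support and $|F|\le4\delta^2\|\zeta\|$. Choose $H(x)$ equal to $0$ near $-\delta$ and to $1$ near $\delta$, with $0\le H'\le1/\delta$. Then $\alpha-d(HF)$ is the required primitive.
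\end{proof}

\subsection{The main construction}

Call a framed structure \emph{$\Lambda$-bounded} if $\|\omega\|,\|\lambda\|\le\Lambda$ and $\lambda\wedge\omega\ge\Lambda^{-1}\vol$.

\begin{prop}\label{prop:main}
For every $\Lambda$ there are $C,\eps_0>0$ with the following property. Let $0<\eps<\eps_0$. For $i=1,\dots,n$, let $(\omega_i,\lambda_i)$ be a $\Lambda$-bounded framed structure, $P_i$ an open set invariant under its Reeb flow, and $\lambda_i^*$ a 1-form on $M$ with $\supp d\lambda_i^*\subset P_i$.

Then there are pairwise disjoint compact sets $V_i\subset P_i$, 1-forms $\lambda_i'$, and continuous affine maps $\mu_i$ from closed 2-forms to 1-forms supported in $V_i$, such that:
\begin{enumerate}
\item $\|\lambda_i'-\lambda_i^*\|<\eps$;
\item $d\lambda_i'$ is supported in $V_i$, and is a pointwise multiple of $\omega+d\mu_i(\omega)$ for every closed $\omega$;
\item if $\|\omega-\omega_i\|<\eps$, then $\|\mu_i(\omega)\|+\|d\mu_i(\omega)\|\le C\eps$.
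\end{enumerate}
\end{prop}
\begin{proof}
By Lemma \ref{lem:tubes}, each $d\lambda_i^*$ is a sum of tube forms $\beta_j$ of $\eps$-tubes for $(\omega_i,\lambda_i)$ in $P_i$. We say that these indices $j$ \emph{belong to} $i$. Apply Lemma \ref{lem:separate} to all the tubes, for all $i$ at once. Take $\eta$ so small that $\gamma_{jm}$ is an $\eps$-curve for $(\omega_i,\lambda_i)$ whenever $j$ belongs to $i$.

Below, $C$ denotes constants depending only on $\Lambda$. The constants in $O(\cdot)$ may depend on all the choices made so far. The Reeb field of $(\omega_i,\lambda_i)$ makes an angle at least $\Lambda^{-3}$ with $\ker\lambda_i$, and we take $\eps_0=\Lambda^{-3}/2$.

\smallskip
\emph{Thin tubes.} Let $\gamma=\gamma_{jm}$, where $j$ belongs to $i$. Choose a frame $e_1,e_2$ of $\ker\lambda_i$ along $\gamma$ consisting of orthogonal vectors of equal length with $\omega_i(e_1,e_2)=1$. Their length lies between $1/C$ and $C$. We can arrange that their covariant derivatives are $O(1)$: parallel transport an orthonormal frame in $\ker\lambda_i$, spread the holonomy rotation evenly along $\gamma$, and rescale. For $\rho=c\delta$, where $c>0$ is a small constant independent of $\delta$, define
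\[
\Theta_{jm}(x,y,t)=\exp_{\gamma(t)}\bigl(xe_1(t)+ye_2(t)\bigr),\qquad x^2+y^2\le\rho^2.
\]
Its partial derivatives are within $O(\delta)$ of $e_1(t),e_2(t),\gamma'(t)$. So it is an immersion for small $\delta$.

It is also injective. If two points have the same image, then their $t$-coordinates differ by $O(\delta)$, since $\gamma$ is a graph in $\Phi_j$. Work in a chart of $M$, and consider the straight segment between the two points in the domain. Along it, the first two partial derivatives are within $O(\delta)$ of a fixed basis of a plane. The third is bounded and lies a definite distance to one side of that plane. So the average of $d\Theta_{jm}$ along the segment is invertible, and the two points coincide.

For small $c$, the images of the $\Theta_{jm}$ are pairwise disjoint by Lemma \ref{lem:separate}, and the image of $\Theta_{jm}$ lies in $\Phi_j(Q_m\times S^1)$. Let $V_i$ be the union of these images over all $j$ belonging to $i$ and all $m$. Write $\Omega_{jm}$ for the form $dx\wedge dy$ in the coordinates $\Theta_{jm}$.

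\smallskip
\emph{The 1-forms.} Rescale a $\Z^2$-periodic partition of unity on $\R^2$ to one subordinate to the squares $Q_m$. It splits $\beta_j$ into tube forms $\beta_{jm}$ supported in $\Phi_j(Q_m\times S^1)$, each of norm $O(1)$ and flux $O(\delta^2)$. Fix a bump function $\psi$ of integral $1$, supported in the open disk of radius $1/2$. Put
\[
\beta'_{jm}=\kappa_{jm}\,\rho^{-2}\,\psi(x/\rho,y/\rho)\,\Omega_{jm},
\]
where $\kappa_{jm}=O(\delta^2)$ is chosen so that $\beta'_{jm}$ and $\beta_{jm}$ have the same flux through $\Phi_j(Q_m\times\{0\})$. Then $\|\beta'_{jm}\|=O(1)$.

By Lemma \ref{lem:primitive}, $\beta'_{jm}-\beta_{jm}$ has a primitive of norm $O(\delta)$ supported in $\Phi_j(Q_m\times S^1)$. Let $\lambda_i'$ be $\lambda_i^*$ plus the sum of these primitives over all $j$ belonging to $i$ and all $m$. A point of $\R^2$ lies in at most four squares, and the number of indices $j$ is independent of $\delta$. So $\|\lambda_i'-\lambda_i^*\|=O(\delta)$, which gives (1) for small $\delta$. Also, $d\lambda'_i=\sum\beta'_{jm}$.

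\smallskip
\emph{The 2-forms.} Given a closed $\omega$, consider the closed form $\xi=\omega-\Omega_{jm}$ on a thin tube. Let $r_s(x,y,t)=(sx,sy,t)$ and $E=x\partial_x+y\partial_y$. Since $r_0^*\xi=0$, the form
\[
\theta=\int_0^1 s^{-1}\,r_s^*(\iota_E\xi)\,ds
\]
is a primitive of $\xi$. On this tube, define $\mu_i(\omega)=-\chi(x/\rho,y/\rho)\,\theta$. Here $\chi$ is a fixed cutoff supported in the open unit disk and equal to $1$ on the disk of radius $1/2$. Then $\omega+d\mu_i(\omega)=\Omega_{jm}$ on the support of $\beta'_{jm}$. This proves (2).

Along $\gamma$, the forms $\Omega_{jm}$ and $\omega_i$ agree on $\ker\lambda_i$, and their kernels make an angle less than $\eps$. Hence $|\omega_i-\Omega_{jm}|\le C\eps+O(\delta)$ on the thin tube. So if $\|\omega-\omega_i\|<\eps$ and $\delta$ is small, then $\|\xi\|\le C\eps$. Reparametrize $\gamma$ by arclength, which does not affect $\theta$. Then $d\Theta_{jm}$ and its inverse are bounded by $C$. Therefore $\|\theta\|\le C\eps\rho$, while the cutoff has derivative at most $C/\rho$. Since the thin tubes are disjoint, (3) follows.
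\end{proof}

\subsection{Some stable homotopies}

Suppose $d\lambda=f\omega$, and let $\mu$ be a 1-form with $df=0$ on its support. Then
\begin{equation}\label{eq:plateau}
d(\lambda+sf\mu)=f\,(\omega+s\,d\mu)\qquad\text{for all }s.
\end{equation}
So a small exact perturbation of $\omega$ can be made through stable structures wherever $f$ is locally constant. The next proposition makes this region large enough.

\begin{prop}\label{prop:stairs}
Let $(\omega_k,\lambda_k)$ be a family of SHS over a closed manifold $L$, with $[\omega_k]$ locally constant, and let $\eps>0$. The family is homotopic, through families of SHS which are $\eps$-close to it and have the same cohomology classes, to a family with $d\tilde\lambda_k=\tilde f_k\tilde\omega_k$ which has the following property.

For each $k_0\in L$ there are an open set $P$ invariant under the Reeb flow of $(\tilde\omega_{k_0},\tilde\lambda_{k_0})$ and a 1-form $\lambda^*$ such that
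\[
\|\lambda^*-\tilde\lambda_{k_0}\|<\eps,\qquad \supp d\lambda^*\subset P,\qquad d\tilde f_k|_P=0\ \text{ for all $k$ near }k_0.
\]
\end{prop}

\begin{proof}
Write $d\lambda_k=f_k\omega_k$, and let $J$ be a compact interval containing the images of all the $f_k$ in its interior. Let $\eta>0$ be small. The letter $C$ denotes constants depending only on the given family.

We will replace $f_k$ by a function of $f_k$, and the difficulty is to keep $f_k\omega_k$ exact. For a bounded Borel function $\sigma$ on $J$, define
\[
e_k(\sigma)=[\sigma(f_k)\omega_k]\in H^2(M;\R)
\]
by integration against closed 1-forms. This is well defined: by (F1) and (F2), the integral against an exact 1-form vanishes. Note that $e_k(\mathrm{id})=0$.

\smallskip
\emph{Step 1: choices near one parameter.} Fix $k_0$. Consider the vector space of step functions with finitely many jumps, all at regular values of $f_{k_0}$. By Sard's theorem it contains a sequence $\sigma_n$ converging uniformly to $\mathrm{id}$ on $J$. Then $e_{k_0}(\sigma_n)\to0$. On this space $e_{k_0}$ has finite-dimensional image, so it has a bounded linear right inverse on that image. Correcting $\sigma_n$ by this inverse gives a step function $\sigma$ with
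\[
|\sigma-\mathrm{id}|<\eta\ \text{ on }J,\qquad e_{k_0}(\sigma)=0.
\]

Let $Z$ be the set of jumps of $\sigma$, and let $T=f_{k_0}^{-1}(Z)$, a closed surface which may be empty. There are $r>0$ and a compact ball $U$ around $k_0$ such that, for $k\in U$, we have identifications
\[
f_k^{-1}(Z+[-r,r])\cong T\times[-r,r],\qquad f_k=c+y,
\]
depending continuously on $k$. Here $y$ is the second coordinate and $c\in Z$ is constant on each component. We call these sets the \emph{collars}. By (F2) and $d\omega_k=0$, in the collars
\[
\omega_k=dy\wedge\zeta_y,
\]
where each $\zeta_y$ is a closed 1-form on $T$. The norm of a form on $T$ will mean the supremum, over $k\in U$, of the norm of its pullback to the collars.

Fix $H(y)$ rising from $0$ near $-r$ to $1$ near $r$. Define $\iota:H^1(T;\R)\to H^2(M;\R)$ by $\iota[\gamma]=[dH\wedge\gamma]$. This map does not depend on $k$. Let $M'$ be the complement of the open collars for $k_0$. By the exact sequence of the pair $(M,M')$, the image of $\iota$ is the kernel of restriction to $M'$.

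Shrink $U$ so that $\|f_k-f_{k_0}\|<r/2$ on it. Let $\hat\sigma$ be any smooth function equal to $\sigma$ outside $Z+(-r/2,r/2)$. On $M'$, the function $\hat\sigma(f_k)$ equals the locally constant function $\sigma(f_{k_0})$. Since $[\omega_k]$ is constant on $U$, the restriction of $e_k(\hat\sigma)$ to $M'$ is independent of both $k$ and $\hat\sigma$. Taking $k=k_0$ and letting $\hat\sigma\to\sigma$ boundedly shows that it is zero. Hence
\begin{equation}\label{eq:image}
e_k(\hat\sigma)\in\im\iota\quad\text{and}\quad e_k(\sigma)\in\im\iota\qquad\text{for all }k\in U.
\end{equation}

Choose a linear map $S$ from $\im\iota$ to closed 1-forms on $T$ with $\iota[Se]=e$. Choose $A>0$ so small that, for all $k\in U$,
\begin{equation}\label{eq:A}
A\,\bigl(1+\max_y\|\zeta_y\|\bigr)\bigl(2+\|dH\|\bigr)<\eta.
\end{equation}
Regular level sets have measure zero, so $e_k(\sigma)$ is continuous in $k$. It vanishes at $k_0$. We can therefore shrink $U$ once more so that, for all $k\in U$, the form $\gamma=-A^{-1}Se_k(\sigma)$ satisfies
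\begin{equation}\label{eq:gamma}
\|\gamma\|<1,\qquad\|dy\wedge\gamma\|<\eta.
\end{equation}

\smallskip
\emph{Step 2: the new 2-forms.} Cover $L$ by the interiors of finitely many such sets $U_1,\dots,U_n$, and index the associated data by $j$. Take a subordinate partition of unity $\chi_j$. Take also cutoffs $\hat\chi_j:L\to[0,1]$ supported in the interior of $U_j$ and equal to $1$ on $\supp\chi_j$. Fix $u\in C_c^\infty(0,1)$ with $\int u=0$ and $\int(u')^2=1$.

The last parameter is a width $w>0$, chosen small after all the others. The intervals $c+(2jw,(2j+2)w)$, for $c\in Z_j$ and $1\le j\le n$, are then pairwise disjoint. Let $\sigma_j^w$ be obtained from $\sigma_j$ by replacing the jump at each $c$ with a smooth monotone transition inside the first half of the corresponding interval. In the second half we add a spike:
\[
u_j(y)=w\,u(y/w-2j-1),\qquad
\tilde\sigma_j=\sigma_j^w+\frac{A_j}{w}\sum_{c\in Z_j}u_j'(\,\cdot-c).
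\]
We have $\int u_j=\int u_j'=0$, $\int(u_j')^2=w$, and $\int|u'_j|\le w$.

The spikes contribute $A_j\,\iota_j[w^{-1}\int u_j'\zeta_y\,dy]$ to $e_k(\tilde\sigma_j)$. This is $O(w)$ because $\int u_j'=0$. So $e_k(\tilde\sigma_j)\to e_k(\sigma_j)$ uniformly on $U_j$ as $w\to0$. By \eqref{eq:image}, for $k\in U_j$ we may define
\[
\gamma_{jk}=-A_j^{-1}S_je_k(\tilde\sigma_j),\qquad \nu_{jk}=u_j(y)\,\gamma_{jk}.
\]
For small $w$, the forms $\gamma_{jk}$ satisfy \eqref{eq:gamma}. Put
\[
\tilde\omega_k=\omega_k+\sum_j\hat\chi_j(k)\,d\nu_{jk}.
\]
The forms $d\nu_{jk}=u_j'\,dy\wedge\gamma_{jk}$ have disjoint supports. So $\|\tilde\omega_k-\omega_k\|\le C\eta$. Moreover, $df_k\wedge\tilde\omega_k=0$.

\smallskip
\emph{Step 3: the new 1-forms.} Let $k\in\supp\chi_j$. We claim that the closed form $\tau_{jk}=\tilde\sigma_j(f_k)\tilde\omega_k$ is exact. For $i\ne j$, the function $\tilde\sigma_j(f_k)$ is locally constant near $\supp\nu_{ik}$, so $\tilde\sigma_j(f_k)\,d\nu_{ik}$ is exact. For the same reason $\sigma_j^w(f_k)\,d\nu_{jk}$ is exact. Therefore
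\[
[\tau_{jk}]=e_k(\tilde\sigma_j)+\Bigl[\frac{A_j}{w}(u_j')^2\,dy\wedge\gamma_{jk}\Bigr]
=e_k(\tilde\sigma_j)+A_j\,\iota_j[\gamma_{jk}]=0.
\]

To find a primitive close to $\lambda_k$, write
\[
\tau_{jk}-d\lambda_k=\bigl(\sigma_j^w(f_k)\tilde\omega_k-f_k\omega_k\bigr)+dy\wedge\xi_y,
\qquad \xi_y=\frac{A_j}{w}\,u_j'\,(\zeta_y+u_j'\gamma_{jk}).
\]
The term in parentheses has norm at most $C\eta$. The forms $\xi_y$ are closed on $T_j$, and $\int\|\xi_y\|\,dy\le A_j(1+\max\|\zeta_y\|)$. With $\bar\xi=\int\xi_y\,dy$, we have
\[
dy\wedge\xi_y=d\Bigl(\int_{-r_j}^y\xi_{y'}\,dy'-H_j\,\bar\xi\Bigr)+dH_j\wedge\bar\xi.
\]
The 1-form in parentheses and the last 2-form are supported in the collars, and both have norm less than $\eta$ by \eqref{eq:A}. So $\tau_{jk}-d\lambda_k$ is the differential of a form of norm less than $\eta$, plus an exact 2-form of norm at most $C\eta$. By (F4), there are 1-forms $\lambda_{jk}$ with
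\[
d\lambda_{jk}=\tau_{jk},\qquad\|\lambda_{jk}-\lambda_k\|\le C\eta.
\]
Put $\tilde\lambda_k=\sum_j\chi_j(k)\lambda_{jk}$. For small $\eta$ it stabilizes $\tilde\omega_k$, with
\[
\tilde f_k=\sum_j\chi_j(k)\,\tilde\sigma_j(f_k).
\]

\smallskip
\emph{Step 4: the homotopy.} Since $\int u_j=0$, the form
\[
\theta_{jk}=f_k\nu_{jk}-\Bigl(\int_{-r_j}^yu_j\Bigr)\gamma_{jk}
\]
is supported in the collars. It has norm $O(w)$ and satisfies $d\theta_{jk}=f_k\,d\nu_{jk}$. Hence
\[
\Bigl(\omega_k+s\sum_j\hat\chi_j(k)\,d\nu_{jk},\ \ \lambda_k+s\sum_j\hat\chi_j(k)\,\theta_{jk}\Bigr),\qquad0\le s\le1,
\]
is an exact stable homotopy whose final 2-form is $\tilde\omega_k$. Follow it by linear interpolation of the 1-form to $\tilde\lambda_k$, using (F3). The whole homotopy stays within $C\eta$ of the original family. We choose $\eta$ so that $C\eta<\eps/2$.

\smallskip
\emph{Step 5: the required property.} Given any $k_0\in L$, let $Z^*$ be the union of the $Z_j$ with $k_0\in\supp\chi_j$. Put $w'=(2n+2)w$ and
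\[
P=\{x\in M:\dist(f_{k_0}(x),Z^*)>2w'\}.
\]
This set is invariant because $df_{k_0}\wedge\tilde\omega_{k_0}=0$. For $k$ near $k_0$, no other index $j$ contributes to $\tilde f_k$, and $\dist(f_k,Z^*)>w'$ on $P$. So $d\tilde f_k=0$ on $P$.

For each $c\in Z^*$, use the collar coordinates of one such $j$ with $c\in Z_j$. There $d\lambda_{k_0}=dy\wedge(c+y)\zeta_y$. Let $\chi$ be a cutoff equal to $1$ on $[-3,3]$ and supported in $(-4,4)$. Near each of these levels set
\[
\lambda^*=\lambda_{k_0}-\chi(y/w')\int_0^y(c+y')\zeta_{y'}\,dy',
\]
and set $\lambda^*=\lambda_{k_0}$ elsewhere. For small $w$ the corrections have disjoint supports. The form $\lambda^*$ is closed where $|y|\le3w'$, so $\supp d\lambda^*\subset P$. Finally, $\|\lambda^*-\lambda_{k_0}\|=O(w)$ uniformly in $k_0$. So $\|\lambda^*-\tilde\lambda_{k_0}\|<\eps$ for small $w$.
\end{proof}

\section{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}

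\begin{proof}[Proof of Theorem \ref{thm:A}]
Choose $\Lambda$ so that every framed structure sufficiently $C^0$-close to a member of the family is $\Lambda$-bounded. Let $\eps$ be small. Constants $C$ will depend only on $\Lambda$.

A $C^0$-small homotopy of the family over $\partial K$ can be inserted into a thin collar of $\partial K$, and this changes the family over $K$ by a $C^0$-small amount. So it suffices to find an approximating stable family whose restriction to $\partial K$ is joined to the given one by a small exact stable homotopy. For the same reason, we may assume that the family over $\partial K$ already has the property in Proposition \ref{prop:stairs}. Write $d\lambda_k=f_k\omega_k$ there. The functions $f_k$ may now be very large, so we choose $0<\eps'\le\eps$ with $\eps'\|f_k\|\le\eps$ for all $k\in\partial K$.

By compactness, $K$ has a finite cover by open sets $U_i$, with points $k_i\in U_i$, open sets $P_i$ invariant under the Reeb flow at $k_i$, and 1-forms $\lambda_i^*$, such that:
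\begin{itemize}
\item $\supp d\lambda_i^*\subset P_i$;
\item $\|\omega_k-\omega_{k_i}\|<\eps'$ and $\|\lambda_k-\lambda_i^*\|<\eps$ for $k\in U_i$;
\item $df_k=0$ on $P_i$ for $k\in U_i\cap\partial K$.
\end{itemize}
At a boundary point, these data come from Proposition \ref{prop:stairs}. At an interior point, take $P_i=M$, $\lambda_i^*=\lambda_{k_i}$, and $U_i$ disjoint from $\partial K$.

Apply Proposition \ref{prop:main} to these data, with $\eps'$ in place of $\eps$. Take a partition of unity $\chi_i$ subordinate to the cover, and cutoffs $\hat\chi_i:K\to[0,1]$ supported in $U_i$ and equal to $1$ on $\supp\chi_i$. Define
\[
\mu_k=\sum_i\hat\chi_i(k)\,\mu_i(\omega_k),\qquad
\omega_k'=\omega_k+d\mu_k,\qquad
\lambda'_k=\sum_i\chi_i(k)\,\lambda_i'.
\]
The sets $V_i$ are disjoint, so $\|\mu_k\|+\|d\mu_k\|\le C\eps'$. Also $\|\lambda_k'-\lambda_k\|<2\eps$. In particular $\lambda_k'\wedge\omega_k'>0$. If $\chi_i(k)>0$, then $\omega_k'=\omega_k+d\mu_i(\omega_k)$ on $V_i$, so $d\lambda_i'$ is a pointwise multiple of $\omega_k'$. Hence $(\omega_k',\lambda_k')$ is stable.

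For $k\in\partial K$, we have $df_k=0$ on $\supp\mu_k$ and $\|f_k\mu_k\|\le C\eps$. By \eqref{eq:plateau}, the path $(\omega_k+s\,d\mu_k,\ \lambda_k+sf_k\mu_k)$ is an exact stable homotopy ending with the 2-form $\omega'_k$. By (F3) we can continue it linearly to $(\omega_k',\lambda_k')$. It stays within $C\eps$ of $(\omega_k,\lambda_k)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Take $K$ to be a disk of any dimension in Theorem \ref{thm:A}. A close approximation is joined to the original family by a linear homotopy of framed structures, fixed over $\partial K$. So the inclusion of SHS in the class $a$ into framed structures in the class $a$ is a weak homotopy equivalence. The latter space deformation retracts linearly onto the pairs $(\omega,*\omega)$. The equation $\omega=\iota_X\vol$ identifies nowhere vanishing 2-forms with nowhere vanishing vector fields, and $X$ is a positive multiple of $R$. The first statement now follows from Theorem \ref{thm:mcduff}. So does the statement about exact homotopies, since a path of framed structures can be smoothed before applying Theorem \ref{thm:A}.

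Now suppose only that $(\omega_0,\lambda_0)$ and $(\omega_1,\lambda_1)$ have homotopic Reeb fields. By Theorem \ref{thm:mcduff} there is an exact nowhere vanishing 2-form $\tau$ in their homotopy class. For large $b$, the forms $b\tau+(1-s)\omega_0+s\omega_1$ are nowhere zero and lie in that class too. Theorem \ref{thm:mcduff} joins the ends of this path to $\omega_0$ and $\omega_1$. This gives a path of framed structures between the two SHS, and we apply Theorem \ref{thm:A} with $K=[0,1]$. The converse statements are immediate.
\end{proof}

\section{Transverse foliations and contact structures}

\begin{prop}\label{prop:taut}
Let $\F$ be a smooth cooriented Reebless foliation on $M$. Two SHS whose 2-forms are cohomologous and positive on $T\F$ are joined by an exact, hypertight stable homotopy.
\end{prop}
\begin{proof}
The linear path between the 2-forms is positive on $T\F$. Extend it to a path of framed structures between the two SHS, and apply Theorem \ref{thm:A}. Positivity on $T\F$ is $C^0$-open, so all the resulting Reeb fields are transverse to $\F$. By Novikov's theorem, a closed transversal to a Reebless foliation is not contractible.
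\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}(c)]
Let $M=T^1\Sigma$. Let $\alpha$ be the canonical contact form, whose Reeb field $X$ generates the geodesic flow, and orient $M$ by $\alpha\wedge d\alpha$. Let $V$ generate the rotation of the fibers, and let $\beta$ be the Levi-Civita connection form, with $\beta(V)=1$. Put $\omega_V=\iota_V(\alpha\wedge d\alpha)$. Up to sign, both $\omega_V$ and $d\beta$ are the pullback of the area form of $\Sigma$. So $(\omega_V,\beta)$ is an SHS with exact 2-form and Reeb field $V$.

Choose the sign in $\alpha_s=\alpha\pm s\beta$ so that $d\alpha_s=d\alpha+s\omega_V$. For small $s\ge0$ this is a contact form with Reeb field positively proportional to $X+sV$. The weak stable foliation of $X$ is smooth and Reebless. It is tangent to $X$ and transverse to $V$. So these contact forms are hypertight for $s>0$, as is $\alpha$ itself. Proposition \ref{prop:taut} joins $(d\alpha_s,\alpha_s)$ to $(\omega_V,\beta)$. Thus $(d\alpha,\alpha)$ is joined to $(\omega_V,\beta)$ by an exact hypertight stable homotopy.

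For a smooth map $u:\Sigma\to S^1$, let $g_u:M\to M$ rotate the fiber over $p$ by $u(p)$. It preserves $\omega_V$ and takes $\beta$ to another stabilizing form. Pushing forward the homotopy and using (F3), we join every $(g_u)_*(d\alpha,\alpha)$ to $(\omega_V,\beta)$ in the same way.

It remains to recall the standard reason that these flows differ. Let $z\in\pi_1(M)$ be the class of the fiber. If the orbit of $X$ over an oriented closed geodesic $c$ has class $h_c$, then the corresponding orbit of $(g_u)_*X$ has class $h_cz^{u(c)}$, where $u(c)$ is the degree of $u$ on $c$. Reversing $c$ inverts this class up to conjugacy. The centralizer of $c$ in $\pi_1(\Sigma)$ is cyclic, so its preimage in $\pi_1(M)$ is abelian. Hence $h_cz^m$ and $h_cz^{m'}$ are conjugate only if $m=m'$. The free homotopy classes of closed orbits, even unoriented, therefore determine $[u]\in H^1(\Sigma;\Z)$.
\end{proof}

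\begin{proof}[Proof of Corollary \ref{cor:contact}]
By the Lutz--Martinet theorem \cite[Chapter 4]{Ge}, every homotopy class of cooriented plane fields contains a positive contact structure. With Theorem \ref{thm:B}, this gives the first sentence of (a).

For the second sentence, take the geodesic flow on $T^1\Sigma$, now oriented by $-\alpha\wedge d\alpha$. A positive Birkhoff section $S$ would satisfy $0<\int_S-d\alpha=-\int_{\partial S}\alpha\le0$, which is impossible.

In (b), both 2-forms are exact, and both Reeb fields are homotopic to the positive normal of the foliation. Apply Theorem \ref{thm:B}.
\end{proof}

\section{Dehn surgery and finite covers}

The first two sentences of Theorem \ref{thm:C} follow from Lemma \ref{lem:rep} and Theorem \ref{thm:B}. It remains to find the hyperbolic examples. We use two known results.

\begin{thm}[Goodman \cite{Go}, Fenley \cite{Fe1}]\label{thm:goodman}
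For each integer $n\ne0$, the $n$-surgery on the figure-eight knot carries a skew $\R$-covered Anosov flow with orientable stable and unstable bundles.
\end{thm}

\begin{thm}[Thurston \cite{Th}, Calegari \cite{Ca}, Fenley \cite{Fe2}]\label{thm:regulating}
A cooriented, uniform, $\R$-covered foliation of a closed hyperbolic 3-manifold is transverse to a pseudo-Anosov flow which has at least one singular orbit.
\end{thm}

See \cite[Appendix D]{BFFP} for this formulation, and Proposition D.4 there for the singular orbit. The weak stable foliation of a skew $\R$-covered Anosov flow is uniform \cite{Th}.

\begin{proof}[Proof of Theorem \ref{thm:C}(a)]
For $|n|\ge5$ the surgered manifold is hyperbolic, by Thurston. Let $\varphi$ be the flow of Theorem \ref{thm:goodman}. Let $\psi$ be the flow given by Theorem \ref{thm:regulating} for the weak stable foliation of $\varphi$. In a foliation chart, a short $\varphi$-segment stays in one plaque, while a short $\psi$-segment meets each plaque at most once. So for small $s,t\ge0$, the equation $\psi^t\varphi^s(x)=x$ forces $t=0$, and then $s=0$. By Lemma \ref{lem:homotopic}, $[\varphi]=[\psi]$. Since $H^2(M;\R)=0$, any representatives of $\varphi$ and $\psi$ are exact stable homotopic.
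\end{proof}

These two flows are not orbit equivalent, since only $\psi$ has singular orbits. For (b), we pull $\psi$ back by different covering maps with a common domain.

\begin{lem}\label{lem:cs}
Let $p_1,p_2:M_1\to M_0$ be orientation preserving local isometries of closed connected oriented 3-manifolds. Let $F$ be an oriented orthonormal framing of $M_0$. Then $p_1^*F$ and $p_2^*F$ become homotopic in a finite cover of $M_1$.
\end{lem}
\begin{proof}
The two framings differ by a map $M_1\to SO(3)$. After passing to a cover of degree at most two, it lifts to a map $v:M_1\to S^3$. For a framing in which the Levi-Civita connection has matrix $a$, consider the real number
\[
\mathrm{CS}=\int\operatorname{tr}\bigl(a\wedge da+\tfrac23a\wedge a\wedge a\bigr).
\]
By the gauge transformation formula for the Chern--Simons form, $\mathrm{CS}(p_2^*F)-\mathrm{CS}(p_1^*F)$ is a nonzero universal constant times $\deg v$. On the other hand, $\mathrm{CS}(p_i^*F)=\deg(p_i)\,\mathrm{CS}(F)$, and both degrees equal $\vol M_1/\vol M_0$. So $\deg v=0$, and $v$ is null-homotopic by Hopf's theorem.
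\end{proof}

We also need the omnipotence of hyperbolic 3-manifold groups.

\begin{thm}[{Wise \cite{Wi}, Agol \cite{Ag}; see also \cite[Theorem 1.2]{Sh}}]\label{thm:omni}
Let $g_1,\dots,g_r$ be nontrivial elements of the fundamental group of a closed hyperbolic 3-manifold, no two of which have conjugate nontrivial powers. There is $\kappa\ge1$ such that, for all positive integers $n_1,\dots,n_r$, some finite quotient gives each $g_l$ the order $\kappa n_l$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:C}(b)]
Let $M_0=\Hy^3/\Gamma$ be the $5$-surgery on the figure-eight knot, with the flows $\varphi,\psi$ from (a). The stable and unstable bundles of $\varphi$ are trivial. So $M_0$ has a smooth oriented orthonormal framing $F$ whose first vector lies in $[\varphi]=[\psi]$. The group $\Gamma$ is arithmetic \cite{Ch}, so it has infinite index in its commensurator in $\mathrm{Isom}^+(\Hy^3)$ \cite{MR}.

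Closed orbits of a pseudo-Anosov flow are homotopically nontrivial. Let $\A$ be the set of axes of the elements of $\Gamma$ represented by singular orbits of $\psi$. It is a nonempty, locally finite, $\Gamma$-invariant set of geodesics. Its stabilizer in $\mathrm{Isom}^+(\Hy^3)$ is closed. The identity component of the stabilizer fixes the endpoints of every axis, so it is trivial. Hence the stabilizer is discrete and contains $\Gamma$ with finite index. We can therefore choose $c_1,\dots,c_N$ in the commensurator so that the sets $\A_i=c_i\A$ are distinct.

For a subgroup $\Delta$ of finite index in $\bigcap_ic_i\Gamma c_i^{-1}$, the isometry $c_i^{-1}$ induces a covering $p_i:\Hy^3/\Delta\to M_0$. The axes of the singular orbits of $\psi_i=p_i^*\psi$ form the set $\A_i$. The pullback by $p_i$ of a representative of $\psi$ represents $\psi_i$ and has exact 2-form. By Lemma \ref{lem:cs}, there is a choice $\Delta_0$ for which all the framings $p_i^*F$ are homotopic. So for every $\Delta$ of finite index in $\Delta_0$, these $N$ representatives are exact stable homotopic.

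It remains to choose $\Delta$ so that the flows are inequivalent. The set $\bigcup_i\A_i$ projects to finitely many distinct unoriented primitive closed geodesics in $\Hy^3/\Delta_0$. Let $g_1,\dots,g_r$ represent them, and let $\ell_1,\dots,\ell_r$ be their lengths. Choose $n_l$ so that the numbers $n_l\ell_l$ are distinct, and let $\Delta$ be the kernel of the quotient from Theorem \ref{thm:omni}. In $\Hy^3/\Delta$, every primitive closed geodesic over the $l$th one has length $\kappa n_l\ell_l$.

Let $\mathcal L_i$ be the set of lengths of the primitive closed geodesics of $\Hy^3/\Delta$ with axes in $\A_i$. The $\A_i$ are distinct unions of $\Delta_0$-orbits, so the sets $\mathcal L_i$ are distinct. An orbit equivalence from $\psi_i$ to $\psi_j$, whether or not it preserves the flow direction, takes singular orbits to singular orbits. By Mostow rigidity it is homotopic to an isometry. It would therefore give $\mathcal L_i=\mathcal L_j$, and so $i=j$.
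\end{proof}

\section{Questions}

\begin{ques}
Does Theorem \ref{thm:A} remain true if $\omega$ is to be approximated in $C^1$? Does it hold in higher dimensions?
\end{ques}

\begin{ques}
Zung asks whether an irreducible atoroidal rational homology sphere has finitely many hypertight SHS up to stable homotopy \cite{Zu}. By Theorem \ref{thm:B}, this is equivalent to the following. Do their Reeb fields lie in finitely many homotopy classes?
\end{ques}

\begin{ques}
The flows in Theorem \ref{thm:C}(c) are conjugate to one another by diffeomorphisms. Can a stable homotopy class on a toroidal manifold contain infinitely many transitive pseudo-Anosov flows up to arbitrary orbit equivalence? The finiteness conjecture predicts that it cannot.
\end{ques}

\end{document}
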